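\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tO}{\widetilde O}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Effective Resistances of Almost All Edges in Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local algorithm for effective resistance receives an edge $(s,t)$ of an $m$-edge graph $G$ and approximates $R_G(s,t)$ using adjacency list queries. Known sublinear algorithms rely on a promise such as expansion. Cai, Chen and Peng showed that, without a promise, a single edge can require $\Omega(m)$ queries.

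We show that such edges are rare in \emph{every} graph, and we determine how rare.
\begin{enumerate}
\item Time $O(\epsilon^{-4}\delta^{-1})$ suffices to $(1\pm\epsilon)$-approximate the resistance of all but a $\delta$ fraction of the edges. This does not depend on the size, the degrees or the spectral gap of the graph, and the dependence on $\delta$ is optimal.
\item There is an algorithm that is correct on \emph{every} edge and, for every $k$, makes $\tO(\epsilon^{-3}m/\sqrt{k})$ queries on all but $k$ edges. For fixed $\epsilon$ its average cost is $\tO(\sqrt m)$. We prove a matching lower bound of $\Omega(m/\sqrt k)$ over the whole range of $k$.
\end{enumerate}
The first result comes from a dimension-free inequality: in any graph, killing the random walk at rate $\lambda$ changes the edge resistances by a mean squared relative error of at most $16\lambda$.
\end{abstract}

\section{Introduction}

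View a graph $G$ with $n$ vertices and $m$ edges as a network of unit resistors. The effective resistance $R_G(s,t)$ is the voltage needed to send a unit current from $s$ to $t$. The values on edges are of particular interest. They are the sampling weights in spectral sparsification \cite{SS11}, and they are the edge marginals of a uniform spanning tree \cite{LP16}.

Laplacian solvers approximate these values after reading the whole graph. On expanders one can do far better: a few short random walks from $s$ and $t$ suffice \cite{AKP19,PLYG21,LS23}. Cai, Chen and Peng \cite{CCP23} asked whether sublinear time is possible on general graphs, and proved that in the worst case it is not. They join two expanders by a bridge $(s,t)$. A hidden change of a few other edges alters $R_G(s,t)$ by a constant factor, and detecting the change takes $\Omega(m)$ queries.

This example has one hard edge. Yet the same bridge makes the spectral gap tiny, so the guarantees based on the gap become trivial for all the other edges too. It is therefore natural to ask how many edges of an arbitrary graph are really hard. We answer this question for two kinds of algorithms. For a small fixed $\epsilon$, the optimal number of queries on all but $k$ edges is
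\[
\Theta(m/k)\ \text{ if the other $k$ answers may be wrong},\qquad
\widetilde\Theta(m/\sqrt k)\ \text{ if every answer must be right}.
\]
The linear bound of \cite{CCP23} is the end $k=O(1)$ of both curves. Throughout, the graph is a worst-case input, and $a=(1\pm\epsilon)b$ means $|a-b|\le\epsilon b$.

\head{Constant time for most edges.} Our first algorithm needs no information about the graph, not even its size.

\begin{restatable}{theorem}{thmconstant}\label{thm:constant}
For all $\epsilon,\delta\in(0,1)$ there is a local algorithm with running time $O(\epsilon^{-4}\delta^{-1})$ such that the following holds in every graph $G$. For all but at most $\delta m$ edges $(s,t)$, the output is $(1\pm\epsilon)R_G(s,t)$ with probability at least $0.9$.
\end{restatable}

The error is multiplicative and the degrees are unrestricted, so the resistances being estimated may be as small as $\Theta(1/n)$ and may vary widely from edge to edge. The dependence on $\delta$ is optimal. For bounded degrees we also obtain the optimal dependence on $\epsilon$.

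\begin{theorem}\label{thm:bounded}
There is a constant $c>0$ such that the following hold for all $\epsilon,\delta\in(0,c)$.
\begin{enumerate}
\item Any local algorithm with the guarantee of Theorem~\ref{thm:constant} makes $\Omega(1/(\epsilon\delta))$ queries. This holds even for connected graphs of degree at most $41$ and success probability $2/3$.
\item On graphs of degree at most $\Delta$, a deterministic algorithm achieves that guarantee with $O(\Delta/(\epsilon\delta))$ queries.
\end{enumerate}
\end{theorem}

\head{Correctness on every edge.} The algorithm of Theorem~\ref{thm:constant} cannot tell whether its input is an exceptional edge. Our second algorithm meets the same correctness requirement as in \cite{CCP23}. It is allowed to work longer on the few edges that need it.

\begin{restatable}{theorem}{thmalways}\label{thm:always}
There is a local algorithm that, given $m$, $\epsilon\in(0,1)$ and any edge $(s,t)$ of any graph $G$, outputs $(1\pm\epsilon)R_G(s,t)$ with probability at least $1-m^{-2}$. For every $k\ge1$, its expected number of queries is $\tO(\epsilon^{-3}m/\sqrt k)$ on all but fewer than $k$ edges.

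A variant with the same correctness guarantee has expected running time $\tO(\epsilon^{-4}\sqrt m)$ on average over the edges.
\end{restatable}

The algorithm is not given $k$. For fixed $\epsilon$, the theorem shows that no graph has more than polylogarithmically many edges that need $\Omega(m)$ queries. The whole trade-off is optimal up to logarithmic factors.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Consider a local algorithm that outputs $(1\pm0.4)R_G(s,t)$ with probability at least $2/3$ on every edge of every graph of degree at most $41$, connected or not. There is an absolute constant $C$ such that, for all integers $k\ge1$ and $M\ge Ck$, some such graph has $m=\Theta(M)$ edges and contains $k$ edges on each of which the algorithm makes $\Omega(m/\sqrt k)$ queries with probability at least $0.1$.
\end{restatable}

Taking $k=\Theta(m)$ shows that the average cost $\sqrt m$ is necessary. We do not claim that the powers of $\epsilon$ in Theorems~\ref{thm:constant} and~\ref{thm:always} are optimal.

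\head{Resistances of grounded graphs.} Let $L$ be the Laplacian and $D$ the degree matrix. For $\lambda>0$ put
\[
R_\lambda(s,t)=(\one_s-\one_t)^\top(L+\lambda D)^{-1}(\one_s-\one_t).
\]
This is the resistance seen by a random walk that is killed after about $1/\lambda$ steps, and it can be estimated locally. The usual comparison between $R_\lambda$ and $R_G$ requires $\lambda$ to be below the spectral gap. Our main technical result is a comparison on average that requires nothing.

\begin{lemma}\label{lem:main}
For every graph $G=(V,E)$ and every $\lambda>0$,
\[
\frac1m\sum_{(s,t)\in E}\ln^2\frac{R_G(s,t)}{R_\lambda(s,t)}\le 16\lambda .
\]
\end{lemma}

Long cycles show that the order $\lambda$ is sharp for $\lambda\le1$, since on the infinite path $R_\lambda=1-\sqrt{\lambda/(2+\lambda)}$ on every edge.

\subsection{Related Work}

Local algorithms for effective resistance were developed in \cite{AKP19,PLYG21,LS23} and sharpened in \cite{YLLW25,CWY26}, among others. The last of these papers studies the optimal query complexity under a promise on the spectral gap. To our knowledge, all previous sublinear bounds for general degrees need a promise on the gap or on a related random walk parameter.

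It is known that, in bounded-degree graphs, most edge resistances are approximately determined by a bounded neighborhood. This follows from the work of Lyons \cite{Lyo05} on spanning trees, and the eigenvalue counts of Lyons and Oveis Gharan \cite{LOG18} make it quantitative. That route bounds the total \emph{additive} error by a small multiple of $n$. It gives no relative guarantee when most edges have resistance far below $n/m$, and it does not certify individual answers.

We use several existing techniques. Entropy bounds on the distance between walks from neighboring vertices are classical; see \cite{BDKY15}. Lemma~\ref{lem:tv}(2) below is a version for killed walks, and the proof of Lemma~\ref{lem:main} modifies that argument. A related averaging phenomenon is the localization of electrical flows \cite{SRS18,GNS26}. Theorem~\ref{thm:always} uses the push procedure of Andersen, Chung and Lang \cite{ACL06} and the bidirectional estimator of Lofgren, Banerjee and Goel \cite{LBG15}. Hiding a cut behind random signs goes back to Goldreich and Ron \cite{GR02}. Our lower bounds combine this with the expanders and hidden edges of \cite{CCP23}. Averaging the cost of a local algorithm over its queries appears in \cite{YYI09}; it differs from averaging over random graphs \cite{BCM24}.

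Part 2 of Theorem~\ref{thm:bounded} uses the divisible sandpile \cite{LP09}, computed by an active-set method as in \cite{WY26}. Li and Yang \cite{LY26} recently used ``$\ell_1$-regularized resistances'' to count spanning trees. We know their work only through its description in \cite{LXYZ26}. The estimator in Appendix~\ref{app:sandpile} is of the same kind and may coincide with theirs, so we claim no priority for it. None of our other results depends on it.

\head{Organization.} Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:grounded} proves Lemma~\ref{lem:main}. Sections~\ref{sec:constant}, \ref{sec:always} and~\ref{sec:lower} prove Theorems~\ref{thm:constant}, \ref{thm:always} and~\ref{thm:lower}. The two parts of Theorem~\ref{thm:bounded} are proved in Appendices~\ref{app:lower} and~\ref{app:sandpile}.

\section{Preliminaries}\label{sec:prelim}

We write $z_+=\max\{z,0\}$ and $z_-=(-z)_+$. The notation $\tO$ hides powers of $\log m$. Arithmetic operations have unit cost.

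\head{Graphs and queries.} Input graphs are simple and unweighted. The degree of $x$ is $d(x)$, and the volume of a vertex set is the sum of its degrees. We put $\|f\|_D^2=\sum_x d(x)f(x)^2$. A local algorithm may ask for the degree of a vertex, the $i$-th neighbor of a vertex, or a uniformly random vertex. Our algorithms use only the first two operations. Our lower bounds allow all three, and allow the algorithm to know $n$ and $m$.

Our algorithms never leave the component of the input edge, and the inequalities behind them add up over components. We therefore assume that $G$ is connected when proving upper bounds. In Theorem~\ref{thm:always} it suffices that $m$ bounds the size of the component.

\head{Effective resistances.} For $s\ne t$ in one component, let $b=\one_s-\one_t$ and $R_G(s,t)=b^\top L^\dagger b$. The first three facts below are in \cite{LP16}. The fourth follows from Friedman's theorem \cite{Fri08}, since $40-2\sqrt{39}>20$.

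\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item (Foster) In a multigraph with $n$ vertices, the sum of the edge resistances is $n$ minus the number of components.
\item $R_G(s,t)$ is the maximum of $\langle b,f\rangle^2/f^\top Lf$, and also the minimum energy of a unit flow from $s$ to $t$. It is a metric on each component, and $R_G(s,t)\ge1/d(s)$.
\item If $G$ is connected, every entry of $\psi=L^\dagger b$ lies in $[\psi(t),\psi(s)]$.
\item There is $B_0$ such that for every $B\ge B_0$ some $40$-regular graph $H_B$ on $B$ vertices has $\lambda_2(L_{H_B})\ge20$. In $H_B$, any demand $\xi$ with sum zero can be routed with energy at most $\|\xi\|_2^2/20$.
\end{enumerate}
\end{lemma}

\head{Killed walks.} The \emph{grounded graph} $G_\lambda$ has an extra vertex $o$, joined to each $x$ by conductance $\lambda d(x)$. Then $R_\lambda(s,t)$ is the effective resistance in $G_\lambda$. The \emph{killed walk} is the random walk on $G_\lambda$, stopped at $o$. At each step it is killed with probability $\lambda/(1+\lambda)$, and otherwise it moves to a uniform neighbor. It makes $1/\lambda$ moves in expectation. Define
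\[
K=(L+\lambda D)^{-1},\qquad \rho_x=\lambda K\one_x,\qquad \pi_x=D\rho_x .
\]
The killed walk from $y$ visits $x$ on average $(1+\lambda)d(x)K(y,x)$ times. The vector $\pi_x$ is the law of the last vertex of the killed walk from $x$, that is, a personalized PageRank vector. We have $\rho_x(y)=\rho_y(x)>0$ and $L\rho_x=\lambda(\one_x-\pi_x)$. Hence, for every $f\in\mathbb R^V$,
\begin{equation}\label{eq:parts}
\sum_{(u,v)\in E}\big(\rho_x(u)-\rho_x(v)\big)\big(f(u)-f(v)\big)=\lambda\Big(f(x)-\E_{y\sim\pi_x}f(y)\Big).
\end{equation}
Let $h_s(y)$ be the probability that the killed walk from $y$ visits $s$. Counting only the visits to $x$ from the first visit to $s$ onward gives
\begin{equation}\label{eq:markov}
K(y,x)\ge h_s(y)K(s,x),\qquad\text{with equality if }x=s .
\end{equation}

\section{Effective Resistances of Grounded Graphs}\label{sec:grounded}

We prove a form of Lemma~\ref{lem:main} that also covers non-adjacent pairs. Lemma~\ref{lem:main} is the case where $w$ is the indicator of $E$.

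\begin{lemma}\label{lem:general}
Let $w\ge0$ be a weight function on unordered pairs of distinct vertices such that $\sum_{\{s,t\}}w(s,t)(f(s)-f(t))^2\le f^\top Lf$ for all $f$. Then
\[
\sum_{\{s,t\}}w(s,t)\ln^2\frac{R_G(s,t)}{R_\lambda(s,t)}\le16\lambda m .
\]
\end{lemma}

The plan is to bound the derivative of $\ln R_\lambda(s,t)$ by a Euclidean distance between $s$ and $t$, in an embedding of small total energy. The entropy method would apply \eqref{eq:parts} to $\ln\rho_x$. That gives every scale of $\rho_x$ the same weight and loses a factor $\log n$. We instead weight each scale by the volume it occupies, so that the weights have a bounded sum.

\begin{proof}
Fix $\lambda$. For $x\in V$ and $r>0$, define
\[
W_x(r)=\sum_{y}d(y)\min\Big\{\frac{\rho_x(y)}{r},1\Big\}^2,
\qquad
g_x(u)=\int_0^{\rho_x(u)}\sqrt{W_x(r)}\,dr .
\]
The function $W_x$ is nonincreasing. We prove two claims about $g_x$ in Section~\ref{sec:claims3}.

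\begin{claim}\label{clm:energy}
For every $x$, we have $g_x^\top Lg_x\le2\lambda$.
\end{claim}

\begin{claim}\label{clm:pair}
For all $s\ne t$, the vector $\phi=K(\one_s-\one_t)$ satisfies
\[
\Big(\frac{\lambda\|\phi\|_D^2}{R_\lambda(s,t)}\Big)^2\le\sum_xd(x)\big(g_x(s)-g_x(t)\big)^2 .
\]
\end{claim}

The derivative of $K$ in $\lambda$ is $-KDK$, so the derivative of $R_\lambda(s,t)$ is $-\|\phi\|_D^2$. Multiply Claim~\ref{clm:pair} by $w(s,t)$ and sum. The hypothesis on $w$ and Claim~\ref{clm:energy} give
\[
\sum_{\{s,t\}}w(s,t)\Big(\frac{\partial}{\partial\lambda}\ln R_\lambda(s,t)\Big)^2
\le\frac1{\lambda^2}\sum_xd(x)\,g_x^\top Lg_x\le\frac{4m}{\lambda}.
\]
This holds for every $\lambda>0$. Since $\one_s-\one_t$ is orthogonal to the kernel of $L$, we have $R_\lambda(s,t)\to R_G(s,t)$ as $\lambda\to0$. Minkowski's integral inequality now yields
\[
\Big(\sum_{\{s,t\}}w(s,t)\ln^2\frac{R_G(s,t)}{R_\lambda(s,t)}\Big)^{1/2}
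\le\int_0^\lambda\sqrt{4m/\mu}\;d\mu=4\sqrt{\lambda m}.\qedhere
\]
\end{proof}

\subsection{Proofs of Claim~\ref{clm:energy} and Claim~\ref{clm:pair}}\label{sec:claims3}

\begin{proof}[Proof of Claim~\ref{clm:energy}]
Let $f(u)=\int_0^{\rho_x(u)}W_x(r)\,dr$. For $a>0$ we have $\int_0^\infty\min\{a/r,1\}^2dr=2a$. Therefore
\[
0\le f(u)\le2\sum_yd(y)\rho_x(y)=2 .
\]
By Cauchy--Schwarz on the interval between $\rho_x(v)$ and $\rho_x(u)$,
\[
\big(g_x(u)-g_x(v)\big)^2\le\big(\rho_x(u)-\rho_x(v)\big)\big(f(u)-f(v)\big).
\]
Sum over the edges and apply \eqref{eq:parts}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:pair}]
By \eqref{eq:markov}, $\rho_x(y)/\rho_x(s)\ge h_s(y)$ for all $x$ and $y$. Since $h_s\le1$, this gives
\[
W_x(\rho_x(s))\ge\|h_s\|_D^2\qquad\text{for every }x .
\]
By symmetry of $K$, we have $\rho_x(s)-\rho_x(t)=\lambda\phi(x)$. If $\phi(x)\ge0$, the monotonicity of $W_x$ gives $g_x(s)-g_x(t)\ge\lambda\phi(x)\|h_s\|_D$. If $\phi(x)<0$, the same holds with $s$ and $t$ exchanged. Thus
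\begin{equation}\label{eq:embed}
\sum_xd(x)\big(g_x(s)-g_x(t)\big)^2\ge\lambda^2X,\qquad
X:=\|\phi_+\|_D^2\|h_s\|_D^2+\|\phi_-\|_D^2\|h_t\|_D^2 .
\end{equation}

Using \eqref{eq:markov} again,
\[
\phi(y)=K(y,s)-K(y,t)\le h_s(y)\big(K(s,s)-K(s,t)\big)=h_s(y)\phi(s).
\]
Also $\phi(s)=(1-h_s(t))K(s,s)\ge0$. Hence $\phi_+\le\phi(s)h_s$. In the same way, $\phi(t)\le0$ and $\phi_-\le|\phi(t)|h_t$. It follows that
\[
\|\phi\|_D^2\le\phi(s)\|\phi_+\|_D\|h_s\|_D+|\phi(t)|\,\|\phi_-\|_D\|h_t\|_D
\le\big(\phi(s)+|\phi(t)|\big)\sqrt X=R_\lambda(s,t)\sqrt X .
\]
Together with \eqref{eq:embed}, this proves the claim.
\end{proof}

\section{Constant Time for Most Edges}\label{sec:constant}

We recall the statement to be proved.

\thmconstant*

It remains to estimate $R_\lambda$. The entries of $K$ can be much larger than $R_\lambda(s,t)$, so we do not estimate them separately and subtract. We reduce the network to three terminals instead.

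\begin{lemma}\label{lem:estimate}
Given $s\ne t$ and $\lambda,\epsilon\in(0,1]$, one can output $(1\pm\epsilon)R_\lambda(s,t)$ with probability at least $0.9$ in time $O(\lambda^{-1}\epsilon^{-2})$.
\end{lemma}

\begin{proof}
The Schur complement of $G_\lambda$ onto $\{s,t,o\}$ is a triangle. Let $c$, $a_s$ and $a_t$ be the conductances of its sides $st$, $so$ and $to$. Put $F(x,y)=xy/(x+y)$, with $F(0,0)=0$. The series and parallel laws give
\[
\sigma:=1/R_\lambda(s,t)=c+F(a_s,a_t).
\]
Let $C_s=c+a_s$. Run the killed walk from $s$ until it reaches $t$ or $o$. Its number of visits to $s$ is geometric with mean $(1+\lambda)d(s)/C_s$, and it ends at $t$ with probability $c/C_s$ \cite[Chapter~2]{LP16}.

Set $\eta=\epsilon/10$. By Chebyshev's inequality, $O(\eta^{-2})$ such walks estimate the mean within a factor $1\pm\eta/4$ and the probability within $\pm\eta/4$. This gives nonnegative estimates $\hat C_s,\hat c_s,\hat a_s$ of $C_s,c,a_s$, each with error at most $\eta C_s$. Do the same from $t$. We choose the constants so that all these bounds hold with probability $0.95$. Let $u\in\{s,t\}$ minimize $\hat C_u$, and output
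\[
1\big/\big(\hat c_u+F(\hat a_s,\hat a_t)\big).
\]

Since $\min\{a_s,a_t\}\le2F(a_s,a_t)$, we have $C_u\le2\min\{C_s,C_t\}\le4\sigma$. So $|\hat c_u-c|\le4\eta\sigma$.

The function $F$ is nondecreasing and homogeneous, and $F(x+z,y+z)\le F(x,y)+z$ for $z\ge0$. For $v\in\{s,t\}$ we have
\[
\hat a_v\le(1+\eta)a_v+\eta c\qquad\text{and}\qquad(1-\eta)a_v\le\hat a_v+\eta c .
\]
Hence $|F(\hat a_s,\hat a_t)-F(a_s,a_t)|\le\eta F(a_s,a_t)+\eta c=\eta\sigma$. The denominator of the output is therefore $(1\pm\epsilon/2)\sigma$, which suffices.

The expected running time is $O(\lambda^{-1}\epsilon^{-2})$. Stopping at $20$ times this bound adds at most $0.05$ to the failure probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Take $\lambda=\epsilon^2\delta/64$. By Lemma~\ref{lem:main}, at most $\delta m$ edges have $\ln(R_G/R_\lambda)>\epsilon/2$. Every other edge has $(1-\epsilon/2)R_G\le R_\lambda\le R_G$. Apply Lemma~\ref{lem:estimate} with accuracy $\epsilon/2$.
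\end{proof}

The same proof gives two extensions. First, it applies verbatim to graphs with arbitrary positive weights. Degrees and edge counts are then weighted, and the oracle must sample a neighbor in proportion to its weight.

Second, let $(s,t)$ be the endpoints of a stationary $j$-step random walk with transition matrix $P$. The weights $w(s,t)=d(s)P^j(s,t)/j$ satisfy the hypothesis of Lemma~\ref{lem:general}, because $1-z^j\le j(1-z)$ on $[-1,1]$. So time $O(j\epsilon^{-4}\delta^{-1})$ handles all such pairs outside a set of probability $\delta$.

\section{Correctness on Every Edge}\label{sec:always}

\thmalways*

To be correct on every edge, the algorithm must verify that $R_\lambda(s,t)$ is close to $R_G(s,t)$. We do so by checking that the killed walks from $s$ and $t$ end in nearly the same distribution. Write $\TV_\lambda(s,t)=\frac12\|\pi_s-\pi_t\|_1$. The next lemma shows that this check is always sound and usually succeeds.

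\begin{lemma}\label{lem:tv}
For every $\lambda>0$:
\begin{enumerate}
\item $|R_G(s,t)-R_\lambda(s,t)|\le\TV_\lambda(s,t)\,R_G(s,t)$ for all $s\ne t$;
\item $\sum_{(s,t)\in E}\TV_\lambda(s,t)^2\le\frac12\lambda m\ln(2m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=\one_s-\one_t$ and $\psi=L^\dagger b$. Then $Kb=KL\psi=\psi-\lambda KD\psi$. Taking the inner product with $b$ gives
\[
R_G(s,t)-R_\lambda(s,t)=\langle\pi_s-\pi_t,\psi\rangle .
\]
By Lemma~\ref{lem:facts}, the entries of $\psi$ lie in an interval of length $R_G(s,t)$. This proves part 1.

For part 2, Pinsker's inequality in both directions and the symmetry of $\rho$ give
\[
4\,\TV_\lambda(s,t)^2\le\sum_xd(x)\big(\rho_x(s)-\rho_x(t)\big)\big(\ln\rho_x(s)-\ln\rho_x(t)\big).
\]
Sum over the edges and use \eqref{eq:parts} with $f=\ln\rho_x$. We have $\rho_x(x)\le1$. By Jensen's inequality, $\E_{y\sim\pi_x}\ln(1/\rho_x(y))\le\ln\sum_yd(y)=\ln(2m)$. So the total is at most $2m\lambda\ln(2m)$.
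\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:always}]
We may assume that $m$ is large and $\epsilon\ge1/m$. Otherwise the stated bounds allow us to read the component and compute the answer exactly. Set $\eta=\epsilon/100$. We use the following test, which is constructed in Section~\ref{sec:claims5}.

\begin{claim}\label{clm:test}
Let $\lambda,\theta\in(0,1]$ be at least $m^{-O(1)}$. There is a test that, with probability at least $1-m^{-4}$, accepts if $\TV_\lambda(s,t)\le\eta$ and rejects if $\TV_\lambda(s,t)>28\eta$. With $T=\lambda^{-1}(\eta^{-1}+\theta m\eta^{-4})$, it makes $\tO(1/\theta+T)$ queries and runs in time $\tO(1/(\lambda\theta)+T)$.
\end{claim}

Let $\lambda_k$ be the largest power of two that is at most $k\eta^2/(m\ln(2m))$. For $\lambda=1,\frac12,\frac14,\dots$, the algorithm does the following.
\begin{enumerate}
\item Run the test with $\theta=\eta^2\sqrt{\lambda/m}$.
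\item If the test accepts or $\lambda=\lambda_1$, stop. Output the median of $O(\log m)$ runs of Lemma~\ref{lem:estimate} with accuracy $\eta$.
\end{enumerate}
It stores the answers to its queries, so it never makes more than $O(m)$ of them.

There are $O(\log m)$ rounds. With probability at least $1-m^{-2}$, all tests and the final estimate are correct. By Lemma~\ref{lem:tv}(2), at most $k/2$ edges have $\TV_{\lambda_k}>\eta$. In particular no edge has $\TV_{\lambda_1}>\eta$. So the algorithm stops at a value of $\lambda$ with $\TV_\lambda(s,t)\le28\eta$. By Lemma~\ref{lem:tv}(1), its output is $(1\pm\eta)(1\pm28\eta)R_G(s,t)=(1\pm\epsilon)R_G(s,t)$.

Round $\lambda$, including a possible final estimate, makes $\tO(\eta^{-2}\sqrt{m/\lambda}+\eta^{-2}/\lambda)$ queries. For $k\le m$ and all but at most $k/2$ edges, the algorithm stops no later than round $\lambda_k$. The number of queries is then
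\[
\tO\Big(\frac{m}{\eta^{3}\sqrt k}+\min\Big\{m,\frac{m}{\eta^4k}\Big\}\Big)=\tO\Big(\frac{m}{\epsilon^3\sqrt k}\Big),
\]
where we bounded the minimum by the geometric mean. The failure event contributes $o(1)$ to the expectation.

For the variant, use $\theta=\eta^2/\sqrt m$. Round $\lambda$ now takes time $\tO(\eta^{-2}\sqrt m/\lambda)$. So the $k$-th largest expected running time among the edges is $\tO(\eta^{-4}m^{3/2}/k)$. The average over $k=1,\dots,m$ is $\tO(\epsilon^{-4}\sqrt m)$.
\end{proof}

\subsection{Proof of Claim~\ref{clm:test}}\label{sec:claims5}

\begin{proof}
Below, ``with high probability'' means with probability $1-m^{-C}$ for a constant $C$ as large as we wish. We use $m^{O(1)}$ killed walks. With high probability all of them have length $O(\lambda^{-1}\log m)$, and we abort if one does not.

\emph{Push.} Start with $g=0$ and maintain $r=\one_s-(L+\lambda D)g$. While some $x$ has $r(x)>\theta d(x)$, let $z=r(x)-\theta d(x)/2$ and increase $g(x)$ by $z/((1+\lambda)d(x))$.

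This step takes time $O(d(x))$ and keeps $r\ge0$. It lowers the sum of the entries of $r$, initially $1$, by $\lambda z/(1+\lambda)\ge\lambda\theta d(x)/4$. So the total time is $O(1/(\lambda\theta))$. A vertex that has been pushed keeps $r(x)\ge\theta d(x)/2$. The pushed vertices therefore have volume at most $2/\theta$, and $O(1/\theta)$ distinct queries are made.

\emph{Estimating one entry.} At the end $0\le r(y)\le\theta d(y)$ for all $y$, and $K\one_s=g+Kr$. By symmetry,
\[
\rho_s(x)=\lambda g(x)+\E_{y\sim\pi_x}\big[r(y)/d(y)\big].
\]
The random variable lies in $[0,\theta]$ and has mean at most $\rho_s(x)$. Put $\tau=\eta/(2m)$. By the Chernoff bound, $O(1+\theta\eta^{-2}\tau^{-1}\log m)$ killed walks from $x$ give an estimate $\hat\rho_s(x)\ge0$ such that, with high probability,
\begin{equation}\label{eq:entry}
|\hat\rho_s(x)-\rho_s(x)|\le\eta\max\{\rho_s(x),\tau\}.
\end{equation}
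One more push, from $t$, lets us estimate $\rho_t(x)$ in the same way.

\emph{The test.} Draw $\Theta(\eta^{-1}\log m)$ independent vertices $x\sim\pi_s$. For each, compute
\[
Y=\big(1-\hat\rho_t(x)/\hat\rho_s(x)\big)_+,
\]
with $Y=1$ if the denominator is zero. Accept if the average $\bar Y$ is at most $8\eta$. The total cost is as claimed.

Let $Z=(1-\rho_t(x)/\rho_s(x))_+$, and let $I$ indicate the event $\rho_s(x)<\tau$. Then $\E Z=\TV_\lambda(s,t)$ and $\E I\le2m\tau=\eta$. We check that \eqref{eq:entry} implies
\[
|Y-Z|\le3\eta+I .
\]
This is clear if $I=1$, so let $I=0$. If $\rho_t(x)\le\rho_s(x)$, both estimates have error at most $\eta\rho_s(x)$, so their ratio has error at most $2\eta/(1-\eta)\le3\eta$. If $\rho_t(x)>\rho_s(x)$, then $Z=0$ and the estimated ratio is at least $(1-\eta)/(1+\eta)\ge1-2\eta$.

By the Chernoff bound, with high probability the sample averages satisfy $\bar I\le2\eta$ and $\E Z/2-\eta\le\bar Z\le2\E Z+\eta$. In particular $|\bar Y-\bar Z|\le5\eta$. If $\E Z\le\eta$, then $\bar Y\le8\eta$. Conversely, $\bar Y\le8\eta$ implies $\bar Z\le13\eta$, and hence $\E Z\le28\eta$.
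\end{proof}

\section{Lower Bound for Correctness on Every Edge}\label{sec:lower}

\thmlower*

We join $\Theta(k)$ expanders of size $B=\Theta(m/k)$ by hidden random edges and take a two-fold cover. In a random cover, most hidden edges have small resistance. In a second cover, the input edge lies in a cut of size two. The covers look the same until the algorithm finds a cycle of hidden edges. This requires about $\sqrt k$ hidden edges, and each takes about $B$ queries to find.

\begin{proof}
Let $B=\lfloor M/k\rfloor$ and $C=\max\{B_0,1600\}$. Take $k$ \emph{left} and $k$ \emph{right} copies of $H_B$, which we call \emph{base blocks}. Let $J$ be a uniformly random matching of size $400k$ between the $kB$ left vertices and the $kB$ right vertices.

Given signs $\sigma:J\to\{\pm1\}$, define $G$ as follows. Each base vertex $x$ gives two vertices $(x,+1)$ and $(x,-1)$. Each base block gives two copies of $H_B$, one for each value of the second coordinate; these are the \emph{blocks} of $G$. Each $xy\in J$ gives two \emph{special} edges, joining $(x,i)$ to $(y,i\sigma(xy))$ for $i=\pm1$. Special edges come last in the adjacency lists.

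The graph $G$ is simple and has degree at most $41$. It has $4k$ blocks and $800k$ special edges, and $m=80kB+800k=\Theta(M)$.

Choose $e_0\in J$ uniformly. The input edge $e$ is one of its two special edges, chosen by a uniform second coordinate at the left endpoint. We consider two distributions of the signs.
\begin{enumerate}
\item In $\mathcal D_1$ the signs are independent and uniform.
\item In $\mathcal D_2$ each base block receives an independent uniform sign. An edge of $J\setminus\{e_0\}$ gets the product of the signs of its two base blocks, and $e_0$ gets the negative of that product.
\end{enumerate}

\begin{claim}\label{clm:gap}
Under $\mathcal D_2$ we always have $R_G(e)\ge1/2$. Under $\mathcal D_1$ we have $R_G(e)\le1/5$ with probability at least $0.95$.
\end{claim}

We strengthen the oracle. A \emph{probe} of a base vertex $x$ reveals whether $x$ is matched in $J$ and, if so, its partner and the sign. One probe answers any degree or neighbor query at $(x,\pm1)$. Uniform sampling gives no information, since the vertex set is fixed. The revealed edges of $J$, including $e_0$, form a multigraph $\Gamma$ on the base blocks. Let $Q=\lfloor B\sqrt k/40000\rfloor$.

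\begin{claim}\label{clm:cycle}
Under $\mathcal D_1$, the probability that $\Gamma$ contains a cycle after at most $Q$ probes is at most $0.05$. Two parallel edges count as a cycle.
\end{claim}

Both claims are proved in Section~\ref{sec:claims6}. Fix $J$ and $e_0$. Under both distributions, the signs on any set of edges that forms a forest on the base blocks are independent and uniform. So every transcript in which $\Gamma$ is a forest has the same probability under $\mathcal D_1$ and $\mathcal D_2$.

Let $p_{\rm low}$ be the probability that the algorithm stops within $Q$ queries, with $\Gamma$ a forest, and outputs less than $0.29$. Define $p_{\rm high}$ in the same way for outputs of at least $0.29$. Neither value depends on the distribution.

A correct output is at least $0.3$ when $R_G(e)\ge1/2$, and at most $0.28$ when $R_G(e)\le1/5$. By Claim~\ref{clm:gap}, $p_{\rm low}\le1/3$ and $p_{\rm high}\le1/3+0.05$. By Claim~\ref{clm:cycle}, under $\mathcal D_1$ the algorithm makes more than $Q$ queries with probability at least $1/3-0.1>0.23$.

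Under $\mathcal D_1$ and given $G$, the input is a uniform special edge. So the same bound holds for some fixed $G$ and a uniform special edge. At least a tenth of the special edges of this graph then lead to more than $Q$ queries with probability at least $0.1$; otherwise the overall probability would be at most $0.2$. This gives at least $80k$ edges, and $Q+1=\Omega(m/\sqrt k)$.
\end{proof}

\subsection{Proofs of Claim~\ref{clm:gap} and Claim~\ref{clm:cycle}}\label{sec:claims6}

\begin{proof}[Proof of Claim~\ref{clm:gap}]
Under $\mathcal D_2$, label $(x,i)$ by $i$ times the sign of the base block of $x$. The only edges joining different labels are the two special edges of $e_0$. The indicator of one label class has energy $2$, so Lemma~\ref{lem:facts}(2) gives $R_G(e)\ge1/2$.

For $\mathcal D_1$, contract each block of $G$. The result has $4k$ vertices and $800k$ edges. Let $R'$ be the resistance of $e$ in this multigraph. By Foster's theorem $\E R'\le1/200$, so $R'\le1/10$ with probability at least $0.95$.

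Take the unit electrical flow between the ends of $e$ in the multigraph. It has energy $R'$ and sends current $R'$ through $e$. Place it on the special edges of $G$. To complete it to a unit flow between the ends of $e$ in $G$, we must route a remaining demand $\xi$, which sums to zero on each block. Since the special edges form a matching,
\[
\|\xi\|_2^2=2(1-R')^2+2(R'-R'^2)\le2 .
\]
By Lemma~\ref{lem:facts}(4), we can route $\xi$ inside the blocks with energy at most $1/10$. Hence $R_G(e)\le R'+1/10$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:cycle}]
The input, and each probe, determines the status of at most one base vertex on each side. So at least $kB-Q-1\ge kB/2$ vertices on each side stay undetermined. The signs are independent of $J$. Given the history, the unrevealed part of $J$ is therefore a uniform matching of known size between the undetermined vertices.

It follows that a probe reveals a new edge with probability at most $p=800/B$, and that the new partner is uniform among the undetermined vertices of the other side. Suppose that $j$ edges have been revealed. A new edge closes a cycle only if the partner lies in one of at most $j$ base blocks, which has probability at most $jB/(kB/2)=2j/k$. At every step $\E j\le1+pQ$. Since $pQ\le\sqrt k/50$, the probability of a cycle is at most
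\[
\frac{2pQ(1+pQ)}{k}\le\frac{2}{50}+\frac{2}{2500}<0.05 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACL06} R. Andersen, F. Chung and K. Lang. Local graph partitioning using PageRank vectors. FOCS, 2006.
\bibitem{AKP19} A. Andoni, R. Krauthgamer and Y. Pogrow. On solving linear systems in sublinear time. ITCS, 2019.
\bibitem{BDKY15} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 2015.
\bibitem{BCM24} A. S. Biswas, R. Cao, C. Marcussen, E. Pyne, R. Rubinfeld, A. Shapira and S. Tauber. Beyond worst case local computation algorithms. arXiv:2403.00129.
\bibitem{CCP23} D. Cai, X. Chen and P. Peng. Effective resistances in non-expander graphs. ESA, 2023. arXiv:2307.01218.
\bibitem{CWY26} G. Cui, Z. Wei and M. Yang. Revisiting local push: faster algorithms and optimal query complexity for PageRank and effective resistance. arXiv:2609.12076.
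\bibitem{Fri08} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 2008.
\bibitem{GR02} O. Goldreich and D. Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 2002.
\bibitem{GNS26} O. Gurel-Gurevich, A. Nachmias and S. Sachdeva. A tight bound on localization of electrical flows. Preprint, 2026.
\bibitem{LP09} L. Levine and Y. Peres. Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. \emph{Potential Anal.}, 2009.
\bibitem{LS23} L. Li and S. Sachdeva. A new approach to estimating effective resistances and counting spanning trees in expander graphs. SODA, 2023.
\bibitem{LXYZ26} R.-H. Li, Q. Xu, Y. Yang and J. Zhou. Nearly optimal Personalized PageRank computation. arXiv:2610.06959.
\bibitem{LY26} Li and Yang. Preprint on $\ell_1$-regularized resistance and counting spanning trees, 2026, as cited in \cite{LXYZ26}.
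\bibitem{LBG15} P. Lofgren, S. Banerjee and A. Goel. Bidirectional PageRank estimation: from average-case to worst-case. WAW, 2015.
\bibitem{Lyo05} R. Lyons. Asymptotic enumeration of spanning trees. \emph{Combin. Probab. Comput.}, 2005.
\bibitem{LOG18} R. Lyons and S. Oveis Gharan. Sharp bounds on random walk eigenvalues via spectral embedding. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{LP16} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{PLYG21} P. Peng, D. Lopatta, Y. Yoshida and G. Goranci. Local algorithms for estimating effective resistance. KDD, 2021.
\bibitem{SRS18} A. Schild, S. Rao and N. Srivastava. Localization of electrical flows. SODA, 2018.
\bibitem{SS11} D. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.
\bibitem{WY26} Z. Wei and M. Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339.
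\bibitem{YLLW25} Y. Yang, R.-H. Li, M. Liao and G. Wang. Improved algorithms for effective resistance computation on graphs. arXiv:2507.04674.
\bibitem{YYI09} Y. Yoshida, M. Yamamoto and H. Ito. An improved constant-time approximation algorithm for maximum matchings. STOC, 2009.
\end{thebibliography}

\appendix

\section{Lower Bound for Most Edges}\label{app:lower}

We prove part 1 of Theorem~\ref{thm:bounded}. We build a chain of about $1/\epsilon$ expanders, each of size about $1/\delta$. One hidden edge decides whether the middle of the chain consists of bridges or lies on a cycle.

\begin{proof}
Let $r=\lfloor1/(12\epsilon)\rfloor$ and $B=\lfloor1/(500\delta)\rfloor$. For small $c$ we have $r\ge1$ and $B\ge B_0$. Fix two distinct \emph{end} vertices in $H_B$.

A \emph{gadget} is a chain of $4r$ copies of $H_B$, in which an edge joins the second end of each copy to the first end of the next. Split the chain into consecutive groups $U_1,\dots,U_4$ of $r$ copies. Call the $r+1$ chain edges that touch $U_3$ \emph{special}.

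Toss a fair coin and add one extra edge $xy$, placed last in both adjacency lists. The vertex $x$ is a uniform non-end vertex of $U_1$. The vertex $y$ is a uniform non-end vertex of $U_2$ on heads, and of $U_4$ on tails. Finally, join any number of independent gadgets into one chain in the same way. The graph is connected and has degree at most $41$, and $n$ and $m$ are not random. Special edges form at least a $1/(81B)$ fraction of all edges.

On heads, each special edge of the gadget is a bridge and has resistance $1$. On tails, its endpoints are also joined by a route through at most $4r$ copies and at most $4r$ other edges. Each copy has resistance diameter at most $1/10$, so this route has resistance at most $5r$. The special edge then has resistance at most $5r/(5r+1)$. Since $\epsilon(10r+1)<1$, a $(1\pm\epsilon)$-approximation determines the coin.

Suppose the algorithm makes at most $q\le rB/200$ queries. Fix a special edge as its input, and fix its random bits and all other gadgets. Run it for at most $q$ queries with the extra edge of this gadget omitted. It queries at most $q$ vertices. For either value of the coin, the real run is identical unless $x$ or $y$ is among them. That has probability at most $2q/(rB/2)\le0.02$. So the algorithm succeeds with probability at most $0.52$.

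By averaging, there is a fixed graph on which the mean success probability over the special edges is at most $0.52$. At most $78\%$ of these edges can have success probability $2/3$ or more. The others form at least a $1/(405B)>\delta$ fraction of all edges, a contradiction. Thus $q>rB/200=\Omega(1/(\epsilon\delta))$.
\end{proof}

\section{Deterministic Algorithm for Bounded Degree}\label{app:sandpile}

We prove part 2 of Theorem~\ref{thm:bounded}. It follows from a bound on the total additive error, valid for all degrees.

\begin{lemma}\label{lem:sandpile}
For every $q\ge1$, a deterministic algorithm with $O(q)$ queries computes, for any edge $(s,t)$, a value $\hat R(s,t)\le R_G(s,t)$. These values satisfy $\sum_{(s,t)\in E}\big(R_G(s,t)-\hat R(s,t)\big)\le2m/q$.
\end{lemma}

\begin{proof}
Breadth-first search decides with $O(q)$ queries whether the volume of $G$ is at most $q$. If it is, output the exact value. Otherwise, for $u\in\{s,t\}$, we compute a vector $g_u\ge0$ such that $\nu_u=\one_u-Lg_u$ satisfies
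\begin{equation}\label{eq:obstacle}
0\le\nu_u(x)\le d(x)/q\ \text{ for all }x,\qquad \nu_u(x)=d(x)/q\ \text{ if }g_u(x)>0 .
\end{equation}

Start with $S=\emptyset$ and $g_u=0$. We maintain that $g_u\ge0$ is supported on $S$ and that $\nu_u(x)=d(x)/q$ on $S$. Then $\nu_u\ge0$ everywhere, and its entries sum to $1$.

While some $x\notin S$ has $\nu_u(x)>d(x)/q$, add $x$ to $S$. The new set has volume less than $q$, so it is a proper subset of $V$. The principal submatrix $L_{SS}$ therefore has an entrywise nonnegative inverse. Add $(\nu_u(x)-d(x)/q)L_{SS}^{-1}\one_x$ to $g_u$, which restores the invariant.

The process ends with \eqref{eq:obstacle}. It reads only the adjacency lists of $S$ and the degrees of their entries, so it makes $O(q)$ queries. We break ties by a fixed rule, so that $g_u$ depends only on $G$, $u$ and $q$.

Let $b=\one_s-\one_t$ and $f=g_s-g_t$, and output $\hat R(s,t)=\langle b,f\rangle$. By \eqref{eq:obstacle}, both $\langle\nu_s-\nu_t,g_s\rangle$ and $\langle\nu_t-\nu_s,g_t\rangle$ are nonnegative. Hence
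\[
0\le f^\top Lf=\hat R(s,t)-\langle\nu_s-\nu_t,g_s-g_t\rangle\le\hat R(s,t).
\]
Lemma~\ref{lem:facts}(2) gives $\hat R(s,t)^2\le R_G(s,t)\,f^\top Lf\le R_G(s,t)\hat R(s,t)$. So $\hat R(s,t)\le R_G(s,t)$. Finally,
\[
\sum_{(s,t)\in E}\hat R(s,t)=\sum_u(Lg_u)(u)=\sum_u\big(1-\nu_u(u)\big)\ge n-\frac{2m}{q},
\]
while the true resistances sum to $n-1$.
\end{proof}

If all degrees are at most $\Delta$, every edge has resistance at least $1/\Delta$. With $q=2\Delta/(\epsilon\delta)$, Lemma~\ref{lem:sandpile} and Markov's inequality show that at most $\delta m$ edges have error greater than $\epsilon/\Delta$. This proves part 2 of Theorem~\ref{thm:bounded}.

\end{document}
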